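\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Lower Bounds at Every Accuracy for Randomized\\ Exact Value Zeroth-Order Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T_\epsilon$ be the number of exact function values that a randomized algorithm needs to minimize a $1$-Lipschitz convex function on the $d$-dimensional unit ball to accuracy $\epsilon$. The lower bound of \citet{ZZQL} stops growing at $d^2/\log d$ once $\epsilon\le d^{-1/2}$. Later work gives $\Omega(d^2+d\log(1/\epsilon))$ for $\epsilon\le d^{-2}$, which leaves a gap of up to a factor $d$. We show that the costs of dimension and accuracy multiply. For all large $d$ and all $0<\epsilon\le1/6$,
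\[
c\,\frac{d^2\log\bigl(1+\frac1{d\epsilon^2}\bigr)}{\log\min\{d,\epsilon^{-2}\}}
\le T_\epsilon\le
C\,d^2\log\Bigl(1+\frac1{d\epsilon^2}\Bigr).
\]
This determines $T_\epsilon$ within a factor $O(\log d)$, uniformly in $\epsilon$. In particular, $T_\epsilon=\Omega(d^2)$ at $\epsilon=d^{-\beta}$ for every $\beta>1/2$, and $T_\epsilon=\Omega(d^2\log(1/\epsilon)/\log d)$ for $\epsilon\le1/d$. We also show that the denominator is necessary for maxima of polynomially many affine functions. Their complexity at $\epsilon=d^{-\beta}$, $1/4<\beta\le1/2$, is $\Theta(d\epsilon^{-2}/\log d)$. For general convex functions this last logarithm remains open. The lower bound hides a signal behind large Gaussian masks and controls the posterior by the reverse logarithmic Sobolev inequality.
\end{abstract}

\section{Introduction}

A zeroth-order method sees its objective only through function values. If the values are exact, $d+1$ of them determine a gradient to any precision. One therefore expects the value complexity of a convex problem to be about $d$ times its gradient complexity. For Lipschitz functions on the Euclidean ball, this suggests the rate
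\begin{equation}\label{eq:rate}
\Psi(d,\epsilon):=d^2\log\Bigl(1+\frac1{d\epsilon^2}\Bigr),
\end{equation}
which has order $d\epsilon^{-2}$ for $\epsilon\ge d^{-1/2}$ and order $d^2\log(1/\epsilon)$ for $\epsilon\le 1/d$.

\citet{ZZQL} confirmed the first of these regimes up to a logarithm. With $m_\epsilon:=\min\{d,\epsilon^{-2}\}$, they proved that randomized algorithms need $\Omega(dm_\epsilon/\log m_\epsilon)$ values. In the second regime their bound does not depend on $\epsilon$. Their hard functions have $O(d^2)$ parameters, as do the quadratics used later by \citet{Dorn}, and exact values eventually identify all of them. The known lower bounds that keep growing as $\epsilon\to0$ are only linear in $d$. This leaves the following question.
\begin{center}
\textbf{\textit{Must the price of scalar feedback be paid again at every scale of accuracy?}}
\end{center}

We show that it must. Our main theorem is the lower bound $T_\epsilon\gtrsim\Psi(d,\epsilon)/\log m_\epsilon$, with no restriction on how small $\epsilon$ is. We complement it with $T_\epsilon\lesssim\Psi(d,\epsilon)$. At $\epsilon=e^{-d}$, for example, the lower bound rises from $d^2$ to $d^3/\log d$, and the upper bound is $O(d^3)$.

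It is natural to try to remove the denominator. We prove that this cannot be done with hard instances of the usual kind. At accuracy $d^{-1/2}$, every maximum of polynomially many affine functions can be minimized with $O(d^2/\log d)$ values. Even with $\exp(d^{o(1)})$ pieces, $o(d^2)$ values suffice.

The lower bound starts from a maximum of $2k$ linear functions with slopes $\theta\pm b_i+\xi_{i,\pm}$. Here $\theta$ is a weak common signal, the $\xi_{i,\pm}$ are standard Gaussian noise, and the masks $b_i$ are Gaussian vectors that are $M$ times larger than the noise. The masks cancel in the average slope, so a good output must correlate with $\theta$. One query carries $O(\log k+\log M)$ units of information about the masks. We show that each unit of Fisher information about $\theta$ costs $\Omega(\log M)$ units of information about the masks. The $\log k$ loss caused by the choice of the active piece is thereby divided by $\log M$. When $M$ is a power of $k$, the loss disappears. We then nest independent copies of this instance, each of which costs $\Omega(d^2)$ queries and uses up a polynomial factor of accuracy.

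\subsection{Our Contributions}
\begin{itemize}
\item We prove $T_\epsilon\gtrsim\Psi(d,\epsilon)/\log m_\epsilon$ for arbitrary adaptive randomized algorithms (Theorem~\ref{thm:main}). This contains the theorem of \citet{ZZQL}, and it improves their bound by an unbounded factor whenever $\epsilon\sqrt d\to0$.
\item We prove $T_\epsilon\lesssim\Psi(d,\epsilon)$ (Theorem~\ref{thm:upper}), so the remaining gap is $O(\log m_\epsilon)$ at every accuracy.
\item We give an algorithm that saves a factor $\log d$ on max-affine functions (Theorem~\ref{thm:poly}). Together with the lower bound, it yields rates that are sharp up to constants on this class (Corollary~\ref{cor:poly}).
\end{itemize}

\section{Related Work}

\paragraph{Zeroth-order optimization.}
The standard upper bounds are due to \citet{Shamir} and \citet{Protasov}; see Section~\ref{sec:known}. \citet{LSV} obtain approximate subgradients from finite differences at a random point. Theorem~\ref{thm:upper} combines that idea with the classical center of gravity method, and its ingredients are standard. The outer loop of Theorem~\ref{thm:poly} is accelerated randomized smoothing, as in \citet{DBW}. Its saving comes from superconcentration of Gaussian maxima, for which hypercontractivity is the usual tool \citep{Chatterjee}.

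\paragraph{Lower bounds.}
Bounds for local oracles \citep{NY,BGP} apply to function values but miss the extra factor $d$. That factor was obtained by \citet{ZZQL} for randomized algorithms, and by \citet{Kerger} for deterministic algorithms at $\epsilon\asymp d^{-1/2}$. \citet{Dorn} prove $\Omega(d\min\{d,\epsilon^{-1/2}\})$ for convex quadratics and, by a separate nested construction, $\Omega(d\log(1/\epsilon))$ for smooth strongly convex functions. Both bounds transfer to the Lipschitz class on the ball. \citet{Vempala} proves $\Omega(d^2/\log^2d)$ for approximating the value of a linear optimization problem from membership queries. \citet{BKM} prove lower bounds quadratic in $d$ for two one-bit first-order oracles. These last two results do not cover real-valued replies.

\paragraph{Origins of the method.}
We take three ideas from \citet{ZZQL}: a random maximum of linear forms, its comparison with the average form, and the product posterior obtained by revealing the active piece. Product structure of this kind also underlies \citet{RV} and \citet{Vempala}. Bounding Fisher information by communication is familiar from distributed estimation \citep{BHO}. A large term $\|Ax\|_\infty$ that conceals a weaker signal appears in the memory lower bounds of \citet{MSSV}. Nesting hard instances goes back to \citet{NY}. Our new step is the use of paired masks with the reverse logarithmic Sobolev inequality of \citet{AKSW}. It replaces the one-step regression estimates of \citet{ZZQL}, and no result of that paper is needed below.

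\paragraph{Basic notation.}
We write $\|\cdot\|$ for the Euclidean norm, $B_2^d$ for its unit ball, and $[k]=\{1,\dots,k\}$. Logarithms are natural. The $N(0,a)$ density is $\varphi_a$, and the $N(0,I_d)$ density is $\gamma_d$. Differential entropy is denoted by $\Ent$. Constants in $\lesssim$, $\gtrsim$ and $\asymp$ are universal unless a dependence is stated.

\section{Problem Setup}

\subsection{Algorithms and Complexity Measures}

Let $\mathcal F$ be the class of convex $1$-Lipschitz functions on $B_2^d$. Other Lipschitz constants only rescale $\epsilon$. Let $\mathcal P_N\subset\mathcal F$ consist of the functions
\[
x\mapsto\max_{i\in[N]}\bigl(\ip{a_i}{x}+c_i\bigr),\qquad \|a_i\|\le1 .
\]
A deterministic $T$-query algorithm chooses $x_1,\dots,x_T\in B_2^d$, each as a Borel function of the earlier values of $f$. It then returns $\widehat x\in B_2^d$ as a Borel function of all $T$ values. In a randomized algorithm these maps also depend measurably on an independent seed. For a class $\mathcal G$, let $T_\epsilon(\mathcal G)$ be the least $T$ for which some randomized algorithm satisfies
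\[
\Pp\Bigl(f(\widehat x)-\min_{B_2^d}f\le\epsilon\Bigr)\ge\frac12\qquad\text{for every }f\in\mathcal G .
\]
We put $T_\epsilon:=T_\epsilon(\mathcal F)$. This is the model of \citet{ZZQL}. Our hard functions are defined on $\R^d$, and all our lower bounds allow queries anywhere in $\R^d$.

\subsection{The Hard Distribution}\label{sec:hard}

Fix an integer $1\le k\le d/4$ and a real number $M\ge1$. Set
\[
\alpha:=\frac8{\sqrt k},\qquad \delta:=\frac1{6M\sqrt k},\qquad \mathcal R:=[k]\times\{+,-\}.
\]
Draw independent vectors
\[
\theta\sim N(0,\alpha^2I_d),\qquad b_i\sim N(0,M^2I_d)\ \ (i\in[k]),\qquad \xi_j\sim N(0,I_d)\ \ (j\in\mathcal R),
\]
and write $b=(b_1,\dots,b_k)$. Define the means, the rows and the objective by
\[
\mu_{i,\pm}:=\theta\pm b_i,\qquad g_j:=\mu_j+\xi_j,\qquad
h(x):=\frac1{12M\sqrt d}\max_{j\in\mathcal R}\ip{g_j}{x}.
\]
The average row is $\theta+\bar\xi$, where $\bar\xi:=\frac1{2k}\sum_j\xi_j$. Let $\theta^\perp$ be the projection of $\theta$ onto the orthogonal complement of $\{g_j-\theta:j\in\mathcal R\}$, and put $y^\star:=-\theta^\perp/\|\theta^\perp\|$. Define the event
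\[
\mathcal E:=\Bigl\{\max_j\|g_j\|\le12M\sqrt d,\quad \|\theta^\perp\|\ge4\sqrt{d/k},\quad \|\bar\xi\|\le\sqrt{d/k}\Bigr\}.
\]
The hard distribution $\mathfrak D_{d,k,M}$ is the law of the pair $(h,y^\star)$ conditioned on $\mathcal E$.

\subsection{Yao's Reduction}

Suppose that, under some distribution on $\mathcal G$, every deterministic $T$-query algorithm reaches accuracy $\epsilon$ with probability at most $1/4$. By Fubini's theorem, the same holds for randomized algorithms. Hence $T_\epsilon(\mathcal G)>T$ \citep{Yao}. It is therefore enough to prove lower bounds for deterministic algorithms on random objectives.

\subsection{Known Upper Bounds for Comparison}\label{sec:known}

For $0<\epsilon\le1/2$, the methods of \citet[Corollary~2]{Shamir} and \citet{Protasov} give, respectively,
\begin{equation}\label{eq:known}
T_\epsilon\lesssim d\epsilon^{-2}\qquad\text{and}\qquad T_\epsilon\lesssim d^2\log(d+1)\log(1/\epsilon).
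\end{equation}
Only the first bound is used below, and only in Section~\ref{sec:upper}.

\section{Main Results}

The basic estimate concerns a single scale.

\begin{theorem}[Distributional lower bound]\label{thm:dist}
There are universal constants $c_1>0$ and $d_0$ with the following property. Let $d\ge d_0$, $1\le k\le d/4$, $M\ge1$, and
\[
T\le c_1\,dk\,\min\Bigl\{1,\frac{\log(2M)}{\log(2k)}\Bigr\}.
\]
If $(h,y^\star)\sim\mathfrak D_{d,k,M}$, then $h\in\mathcal P_{2k}$ and $h(y^\star)\le-2\delta$. Every deterministic algorithm that evaluates $h$ at $T$ points of $\R^d$ and returns $\widehat x\in B_2^d$ satisfies
\[
\Pp\bigl(h(\widehat x)\le-\delta\bigr)\le\frac18 .
\]
\end{theorem}

Tuning $k$ and $M$, and nesting independent copies, gives the main theorem.

\begin{theorem}[Lower bound at every accuracy]\label{thm:main}
There are universal constants $c>0$ and $d_0$ such that, for all $d\ge d_0$ and $0<\epsilon\le1/6$,
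\[
T_\epsilon\ge c\,\frac{d^2\log\bigl(1+\frac1{d\epsilon^2}\bigr)}{\log\min\{d,\epsilon^{-2}\}} .
\]
If $\epsilon>d^{-4}$, the same bound holds for $T_\epsilon(\mathcal P_d)$.
\end{theorem}

\begin{corollary}[High-accuracy regime]
For $\eta>0$, $d\ge d_0$ and $\epsilon\le d^{-1/2-\eta}$,
\[
T_\epsilon\gtrsim\min\{\eta,1\}\,\frac{d^2\log(1/\epsilon)}{\log d}.
\]
\end{corollary}

The next two theorems show how close these bounds are to optimal.

\begin{theorem}[Upper bound at every accuracy]\label{thm:upper}
For all $d\ge1$ and $0<\epsilon\le1/6$, we have $T_\epsilon\lesssim\Psi(d,\epsilon)$.
\end{theorem}

\begin{theorem}[Max-affine objectives]\label{thm:poly}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For every $\eta\in(0,1/4]$ there are $C_\eta$ and $d_\eta$ such that, for $d\ge d_\eta$, $N\ge1$ and $d^{-1}\le\epsilon\le d^{-1/4-\eta}$,
\[
T_\epsilon(\mathcal P_N)\le C_\eta\,\frac{d}{\epsilon^2}\,\kappa,\qquad\text{where }\ \kappa:=\frac{\log(2+\log N/\log d)}{\log d}.
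\]
\item For all $d,N\ge1$ and $0<\epsilon\le1$, we have $T_\epsilon(\mathcal P_N)\le(d+1)(N+1)$.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:poly}, with monotonicity in $\epsilon$ and $N$, give matching bounds.

\begin{corollary}[Sharp rates]\label{cor:poly}
Fix $\beta>1/4$ and let $\epsilon=d^{-\beta}$. As $d\to\infty$,
\[
T_\epsilon(\mathcal P_d)=
\begin{cases}
\Theta\bigl(d^{1+2\beta}/\log d\bigr),&\beta\le1/2,\\
\Theta(d^2),&\beta>1/2 .
\end{cases}
\]
The first case also holds for $\mathcal P_N$ whenever $d\le N\le d^{O(1)}$.
\end{corollary}

\begin{table}[h]
\centering\small
\begin{tabular}{@{}lccc@{}}
\toprule
Regime & Previous lower bound & Theorem~\ref{thm:main} & Theorem~\ref{thm:upper}\\
\midrule
$\epsilon\ge d^{-1/2}$ & $d\epsilon^{-2}/\log(1/\epsilon)$ & $d\epsilon^{-2}/\log(1/\epsilon)$ & $d\epsilon^{-2}$\\
$\epsilon=d^{-\beta}$, $\frac12<\beta<2$ & $d^2/\log d$ & $d^2$ & $d^2\log d$\\
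$\epsilon\le d^{-2}$ & $d^2+d\log(1/\epsilon)$ & $d^2\log(1/\epsilon)/\log d$ & $d^2\log(1/\epsilon)$\\
\bottomrule
\end{tabular}
\caption{Orders of the bounds on $T_\epsilon$. The previous bounds are from \citet{ZZQL} in the first two rows and from \citet{Dorn} in the third.}
\end{table}

We do not determine $T_\epsilon$ up to a constant on the full class $\mathcal F$: a factor $\log m_\epsilon$ separates Theorems~\ref{thm:main} and~\ref{thm:upper}. In the range of Theorem~\ref{thm:poly}(a), no family of max-affine functions with $\exp(d^{o(1)})$ pieces can give a lower bound of order $d\epsilon^{-2}$.

\section{Proofs of the Main Lower Bounds}

Theorem~\ref{thm:dist} rests on a geometric lemma and an information estimate. Both refer to the Gaussian law of Section~\ref{sec:hard} before conditioning on $\mathcal E$.

\begin{lemma}[Geometry of the hard instance]\label{lem:geom}
For all large $d$, we have $\Pp(\mathcal E)\ge1/2$, uniformly in $k$ and $M$. On $\mathcal E$, the function $h$ belongs to $\mathcal P_{2k}$ and $h(y^\star)\le-2\delta$. Moreover, on $\mathcal E$, every $x\in B_2^d$ with $h(x)\le-\delta$ satisfies $\ip\theta x\le-\sqrt{d/k}$.
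\end{lemma}

\begin{proof}
Each $g_j$ is centered Gaussian with covariance $(\alpha^2+M^2+1)I_d\preceq66M^2I_d$. The vectors $g_j-\theta$ are independent of $\theta$, so $\|\theta^\perp\|^2\sim(64/k)\chi^2_{d-2k}$, where $d-2k\ge d/2$. Also $\|\bar\xi\|^2\sim\chi_d^2/(2k)$. Hence
\[
\Pp(\mathcal E^c)\le(2k+1)\Pp(\chi^2_d>2d)+\Pp(\chi^2_{d-2k}<d/4),
\]
which tends to zero exponentially in $d$.

On $\mathcal E$, all slopes of $h$ have norm at most $1$. Since $\ip{g_j}{y^\star}=-\|\theta^\perp\|$ for every $j$, we get $h(y^\star)\le-1/(3M\sqrt k)=-2\delta$. If $h(x)\le-\delta$, averaging over the rows gives $\ip{\theta+\bar\xi}{x}\le-2\sqrt{d/k}$. The bound on $\|\bar\xi\|$ finishes the proof.
\end{proof}

\begin{proposition}[Posterior energy]\label{prop:energy}
If a deterministic algorithm evaluates $h$ at $T$ points of $\R^d$ and returns $\widehat x\in B_2^d$, then
\[
\E\ip\theta{\widehat x}^2\le\alpha^2+2\alpha^4\,T\Bigl(1+\frac{8\log(2k)}{\log(1+2M^2)}\Bigr).
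\]
\end{proposition}

We prove the proposition in Sections~\ref{sec:energy} and~\ref{sec:info}, after deducing the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Since $1+2M^2\ge2M$, the assumption on $T$ and Proposition~\ref{prop:energy} give $\E\ip\theta{\widehat x}^2\le\alpha^2+18\alpha^4c_1dk$. By Lemma~\ref{lem:geom} and Markov's inequality,
\[
\Pp\bigl(h(\widehat x)\le-\delta\mid\mathcal E\bigr)\le\frac{2k}d\,\E\ip\theta{\widehat x}^2\le\frac{128}d+36\cdot64^2c_1 .
\]
This is at most $1/8$ for $c_1=2^{-22}$ and $d\ge2048$. The other assertions are part of Lemma~\ref{lem:geom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{One scale.} Suppose that $d^{-4}<\epsilon\le1/6$. Take
\[
k:=\Bigl\lfloor\min\Bigl\{\frac d4,\frac1{36\epsilon^2}\Bigr\}\Bigr\rfloor\ge1,\qquad M:=\frac1{6\epsilon\sqrt k}\ge1 .
\]
Then $\delta=\epsilon$, $k\asymp m_\epsilon$ and $2k\le m_\epsilon\le d$. An $\epsilon$-optimal point satisfies $h(\widehat x)\le-\delta$. Theorem~\ref{thm:dist} and Yao's reduction give
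\[
T_\epsilon(\mathcal P_d)\gtrsim d\,m_\epsilon\min\Bigl\{1,\frac{\log(2M)}{\log m_\epsilon}\Bigr\}.
\]
If $\epsilon\ge d^{-1/2}$, the claim follows from $\Psi(d,\epsilon)\le d\epsilon^{-2}$ and $M\ge1$. If $\epsilon<d^{-1/2}$, then $m_\epsilon=d$ and $2M\ge\max\{2,2/(3\epsilon\sqrt d)\}$. In this case $\log(1+1/(d\epsilon^2))$ is at most a constant times $\log(2M)$, and it is also at most $8\log d$. The claim follows again.

\medskip\noindent
\emph{The nested instance.} Now suppose that $\epsilon\le d^{-4}$. Take $k=M=\lfloor d/4\rfloor$, and put
\[
\rho:=\frac\delta{20},\qquad T_0:=\lfloor c_1dk\rfloor,\qquad S:=\Bigl\lfloor\frac{\log(1/\epsilon)}{4\log d}\Bigr\rfloor\ge1 .
\]
For large $d$ we have $T_0\asymp d^2$ and $\rho\ge d^{-2}$, so that $\epsilon\le\rho^{2S}$. Draw independent pairs $(h_s,y_s^\star)\sim\mathfrak D_{d,k,M}$ for $s\in[S]$. Set $F_{S+1}:=0$, and define
\[
\phi_s(y):=\max\Bigl\{h_s(y)+\tfrac74\delta,\ \|y\|-1-\tfrac14\delta\Bigr\},\qquad
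F_s(y):=\max\Bigl\{\phi_s(y),\ \rho^2F_{s+1}\Bigl(\frac{y-y_s^\star}\rho\Bigr)\Bigr\}.
\]
By downward induction, each $F_s$ is convex, nonnegative and $1$-Lipschitz on $\R^d$.

Let $z_{S+1}:=0$ and $z_s:=y_s^\star+\rho z_{s+1}$. Then $\|z_s\|\le2$ and $\|z_s-y_s^\star\|\le\delta/4$. Since $h_s(y_s^\star)\le-2\delta$, it follows that $\phi_s(z_s)\le0$, and inductively that $F_s(z_s)=0$. Thus
\[
f(x):=\tfrac12F_1(2x)
\]
belongs to $\mathcal F$ and attains its minimum $0$ at $z_1/2\in B_2^d$.

\medskip\noindent
\emph{Each level hides the later ones.} For every $y\in\R^d$ we claim that
\begin{align}
\phi_s(y)>\delta/4&\quad\Longrightarrow\quad F_s(y)=\phi_s(y),\label{eq:hide}\\
\phi_s(y)\le\delta/4&\quad\Longrightarrow\quad \tfrac23y\in B_2^d\ \text{ and }\ h_s\bigl(\tfrac23y\bigr)\le-\delta.\label{eq:solve}
\end{align}
The second term in the definition of $F_s$ is $\rho$-Lipschitz and vanishes at $z_s$. If $\phi_s(y)>\delta/4$, this term is therefore at most
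\[
\rho(\|y\|+2)\le\rho\bigl(\phi_s(y)+4\bigr)\le\rho(1+16/\delta)\,\phi_s(y)\le\phi_s(y).
\]
This proves \eqref{eq:hide}. If $\phi_s(y)\le\delta/4$, then $\|y\|\le3/2$ and $h_s(y)\le-\frac32\delta$. Positive homogeneity of $h_s$ gives \eqref{eq:solve}.

Give each $x\in\R^d$ the local coordinates $y^{(1)}:=2x$ and $y^{(s+1)}:=(y^{(s)}-y_s^\star)/\rho$. Say that $x$ \emph{clears} level $s$ if $\phi_r(y^{(r)})\le\delta/4$ for all $r\le s$. We always have $f(x)\ge\frac12\rho^{2(s-1)}\phi_s(y^{(s)})$. Since $2\rho^2\le\delta/4$, every $x$ with $f(x)\le\epsilon$ clears level $S$.

If $x$ does not clear level $s$, let $r\le s$ be the first index with $\phi_r(y^{(r)})>\delta/4$. Then \eqref{eq:hide} gives
\begin{equation}\label{eq:reply}
f(x)=\tfrac12\max_{l\le r}\rho^{2(l-1)}\phi_l(y^{(l)}).
\end{equation}
The right side is determined by the first $s-1$ pairs and, when $r=s$, by the single value $h_s(y^{(s)})$.

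\medskip\noindent
\emph{Adding the costs.} Fix a deterministic algorithm with $T\le ST_0/2$ queries, and call its output $x_{T+1}$. Put $t_0:=1$. Let $t_s$ be the first $t\le T+1$ for which $x_t$ clears level $s$, with $t_s=\infty$ if there is none. The sequence $(t_s)$ is nondecreasing. Call level $s$ \emph{short} if $t_s<\infty$ and $t_s-t_{s-1}<T_0$.

Condition on the first $s-1$ pairs. By \eqref{eq:reply}, they determine the run up to the choice of $x_{t_{s-1}}$. Starting at that time, simulate at most $T_0$ steps as follows. Evaluate $h_s$ at the coordinate $y^{(s)}$ of the current point. If the point clears level $s$, stop and return $\frac23y^{(s)}$. Otherwise compute the reply from \eqref{eq:reply} and continue. Return $0$ if no such point is found.

This is a deterministic algorithm for $h_s$ with at most $T_0$ queries. By \eqref{eq:solve}, it returns a point of $B_2^d$ with value at most $-\delta$ whenever level $s$ is short. By Theorem~\ref{thm:dist}, each level is therefore short with probability at most $1/8$.

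If the output is $\epsilon$-optimal, then $\sum_s(t_s-t_{s-1})\le T\le ST_0/2$, so at least $S/2$ levels are short. By Markov's inequality, this has probability at most $1/4$. Yao's reduction gives
\[
T_\epsilon>\frac{ST_0}2\gtrsim\frac{d^2\log(1/\epsilon)}{\log d}\gtrsim\frac{\Psi(d,\epsilon)}{\log m_\epsilon}.\qedhere
\]
\end{proof}

\subsection{Posterior Energy under Augmented Information}\label{sec:energy}

Fix the algorithm in Proposition~\ref{prop:energy}, and fix an order on $\mathcal R$. Write $G=(g_j)_{j\in\mathcal R}$. At the query $x_t$, let $Y_t:=\max_j\ip{g_j}{x_t}$. Let $j_t$ be the first index attaining this maximum, and let $i_t\in[k]$ be the pair containing $j_t$. For the analysis, we record $j_t$ and the values at $x_t$ of \emph{both} rows of that pair.

We use orthonormal coordinates for these data. Call $t$ \emph{fresh} if $x_t\notin\operatorname{span}\{x_s:s<t,\ i_s=i_t\}$. For fresh $t$, let $u_t$ be the normalized component of $x_t$ orthogonal to this span, and put
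\[
\zeta_t=(\zeta_t^+,\zeta_t^-):=\bigl(\ip{g_{i_t,+}}{u_t},\ \ip{g_{i_t,-}}{u_t}\bigr).
\]
For other $t$, put $\zeta_t:=0$. The augmented transcript is $\tau:=(j_t,\zeta_t)_{t\le T}$.

Any formal sequence $\tau$ determines, recursively and in a Borel way, the queries, the fresh times, the vectors $u_t$, the replies $Y_t$ and the output. Indeed, $x_t$ is a linear combination of the $u_s$ with $s\le t$ and $i_s=i_t$. Let $\nu$ be the measure on formal sequences obtained by taking, successively for $t=1,\dots,T$, counting measure for $j_t$ and then either Lebesgue measure on $\R^2$ or the unit mass at $0$ for $\zeta_t$, according as $t$ is fresh or not. Define
\begin{align*}
H_{i,\pm}(\tau)&:=\{g\in\R^d:\ip g{u_t}=\zeta_t^\pm\text{ for all fresh $t$ with }i_t=i\},\\
C_j(\tau)&:=\{g\in H_j(\tau):\ip g{x_t}\le Y_t\text{ for all $t$, strictly if }j<j_t\}.
\end{align*}
The sets $C_j$ are convex. Let $\sigma_j$ be Lebesgue measure on the affine space $H_j$, taken to be a unit mass when $H_j$ is a point.

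\begin{lemma}[Product likelihood]\label{lem:product}
Given $(\theta,b)$, the transcript has the $\nu$-density
\[
p(\tau\mid\theta,b)=\prod_{j\in\mathcal R}L_j(\mu_j),\qquad L_j(\mu):=\int_{C_j(\tau)}\gamma_d(g-\mu)\,\sigma_j(dg).
\]
Given $(\tau,\theta,b)$, the rows are independent. Almost surely, each $L_j$ is positive, smooth and log-concave, and
\begin{equation}\label{eq:D}
D_j:=-\nabla^2\log L_j(\mu_j)=I_d-\Cov(g_j\mid\tau,\theta,b),\qquad 0\preceq D_j\preceq I_d .
\end{equation}
\end{lemma}

\begin{proof}
First prescribe $j_1,\dots,j_T$, and answer query $t$ with row $j_t$, whether or not it is maximal. Given $\zeta_1,\dots,\zeta_{t-1}$, the compatible arrays $G$ form an affine subspace. If $t$ is fresh, then $\zeta_t^+$ and $\zeta_t^-$ are coordinates along two orthonormal directions parallel to this subspace. Its Lebesgue measure thus splits into $d\zeta_t$ and Lebesgue measure on the next subspace. Repeated use of Tonelli's theorem decomposes $dG$ into the measure on $(\zeta_t)$ prescribed by $\nu$ and the measures $\bigotimes_j\sigma_j$.

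By induction on $t$, the prescribed run agrees with the true run exactly when $G\in\prod_jC_j(\tau)$. Restricting to this event and summing over the index sequences, we get
\[
\int\Phi(\tau(G),G)\,dG=\int\nu(d\tau)\int_{\prod_jC_j(\tau)}\Phi(\tau,G)\prod_j\sigma_j(dg_j)
\]
for every Borel $\Phi\ge0$. Inserting the density $\prod_j\gamma_d(g_j-\mu_j)$ gives the likelihood. It also shows that the rows are conditionally independent, with $\sigma_j$-densities $\mathbf 1_{C_j}(g)\gamma_d(g-\mu_j)/L_j(\mu_j)$.

Transcripts with $\sigma_j(C_j)=0$ for some $j$ have probability zero. For all others, $L_j$ is positive and smooth, and it is log-concave by Pr\'ekopa's theorem. Differentiating twice under the integral gives the identity in \eqref{eq:D}. Log-concavity gives $D_j\succeq0$, and the identity gives $D_j\preceq I_d$.
\end{proof}

The central quantity is the total Fisher information about the means,
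\[
\mathcal J:=\sum_{j\in\mathcal R}\E\tr D_j .
\]
Because the likelihood is a product over rows, $\mathcal J$ controls what is learned about $\theta$ and also forces information to be learned about $b$. We begin with $\theta$.

\begin{lemma}[Signal estimate]\label{lem:signal}
We have $\E\ip\theta{\widehat x}^2\le\alpha^2+\alpha^4\mathcal J$.
\end{lemma}

\begin{proof}
Put $s_j:=\E[\xi_j\mid\tau,\theta,b]$. For $j\ne j'$, conditional independence gives $\E\ip{s_j}{s_{j'}}=\E\ip{\xi_j}{\xi_{j'}}=0$. By \eqref{eq:D} and the law of total variance, $\E\|s_j\|^2=\E\tr D_j$. Hence $\E\|\sum_js_j\|^2=\mathcal J$.

The centered Gaussian vector $\theta-\alpha^2\sum_j\xi_j$ is uncorrelated with every row. It is therefore independent of $G$, and so of $\tau$. Consequently,
\[
\E[\theta\mid\tau]=\alpha^2\,\E\Bigl[\sum_js_j\Bigm|\tau\Bigr],\qquad \E\bigl\|\E[\theta\mid\tau]\bigr\|^2\le\alpha^4\mathcal J .
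\]
The function $\theta\mapsto p(\tau\mid\theta)$, obtained by integrating out $b$, is smooth and is log-concave by Pr\'ekopa's theorem. The Brascamp--Lieb inequality thus gives $\Cov(\theta\mid\tau)\preceq\alpha^2I_d$. Since $\widehat x$ is a function of $\tau$ with norm at most $1$, we have $\E[\ip\theta{\widehat x}^2\mid\tau]\le\alpha^2+\|\E[\theta\mid\tau]\|^2$. Taking expectations proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:energy}}\label{sec:info}

Put $v:=1+2M^2$, and let
\[
\mathcal I:=\E\log\frac{p(\tau\mid\theta,b)}{p(\tau\mid\theta)}
\]
be the mutual information between $b$ and $\tau$ given $\theta$. We bound it from both sides.

\begin{lemma}[Information supplied by the queries]\label{lem:supply}
We have $\mathcal I\le4T\log(2k)+\frac T2\log v$.
\end{lemma}

\begin{proof}
All sums and products in this proof run over fresh times. Put $w_t:=(\zeta_t^+-\zeta_t^-)/\sqrt2$ and
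\[
R(\tau,\theta):=\prod_t\varphi_1\Bigl(\frac{\zeta_t^++\zeta_t^-}{\sqrt2}-\sqrt2\ip\theta{u_t}\Bigr).
\]
Enlarging each $C_j$ to $H_j$ in Lemma~\ref{lem:product} gives
\begin{equation}\label{eq:dom1}
p(\tau\mid\theta,b)\le R(\tau,\theta)\prod_t\varphi_1\bigl(w_t-\sqrt2\ip{b_{i_t}}{u_t}\bigr).
\end{equation}
For a fixed $\tau$, the variables $\ip{b_{i_t}}{u_t}$ are independent $N(0,M^2)$ under the prior. Integrating out $b$ yields
\begin{equation}\label{eq:dom2}
p(\tau\mid\theta)\le R(\tau,\theta)\prod_t\varphi_v(w_t).
\end{equation}
For each $a>0$, define
\[
q_a(\tau\mid\theta):=(2k)^{-T}R(\tau,\theta)\prod_t\varphi_a(w_t).
\]
Integrating from the last step backwards shows that $q_a(\cdot\mid\theta)$ is a probability density with respect to $\nu$. Nonnegativity of relative entropy and \eqref{eq:dom2} give
\[
0\le\E\log\frac{p(\tau\mid\theta)}{q_{2v}(\tau\mid\theta)}\le T\log(2k)+\frac T2\log2-\frac1{4v}\E\sum_tw_t^2 .
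\]
Thus $\frac1{2v}\E\sum_tw_t^2\le3T\log(2k)$. Using nonnegativity of relative entropy once more, and then \eqref{eq:dom1} with $\varphi_1\le(2\pi)^{-1/2}$, we obtain
\[
\mathcal I\le\E\log\frac{p(\tau\mid\theta,b)}{q_v(\tau\mid\theta)}\le T\log(2k)+\frac T2\log v+\frac1{2v}\E\sum_tw_t^2 .
\]
The lemma follows.
\end{proof}

\begin{lemma}[Information required by the masks]\label{lem:demand}
We have $\mathcal J\log v\le4\mathcal I$.
\end{lemma}

\begin{proof}
Fix $(\tau,\theta)$, and let $\pi=e^{-U}$ be the posterior density of $b\in\R^{dk}$. By Lemma~\ref{lem:product},
\[
U(b)=\frac{\|b\|^2}{2M^2}-\sum_{i=1}^k\bigl(\log L_{i,+}(\theta+b_i)+\log L_{i,-}(\theta-b_i)\bigr)+\text{const}.
\]
Hence $M^2\nabla^2U$ is block diagonal, with blocks $I_d+M^2(D_{i,+}+D_{i,-})$. The eigenvalues of $D_{i,+}+D_{i,-}$ lie in $[0,2]$. On this interval, concavity gives $\log(1+M^2\lambda)\ge\frac\lambda2\log v$. Therefore
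\[
\log\det(M^2\nabla^2U)\ge\frac{\log v}2\sum_j\tr D_j .
\]
The reverse logarithmic Sobolev inequality, stated in Appendix~\ref{app:tools}, gives
\[
\int\log\det(M^2\nabla^2U)\,d\pi\le dk\log(2\pi eM^2)-2\Ent(\pi)=2\bigl(\Ent(b)-\Ent(\pi)\bigr),
\]
where $\Ent(b)$ is the entropy of the prior. Since $b$ is independent of $\theta$, the expectation of the right side over $(\tau,\theta)$ is $2\mathcal I$. Combining the last two displays gives $\frac12\mathcal J\log v\le2\mathcal I$.
\end{proof}

Lemmas~\ref{lem:supply} and~\ref{lem:demand} give $\mathcal J\le2T+16T\log(2k)/\log v$. Substituting this into Lemma~\ref{lem:signal} proves Proposition~\ref{prop:energy}. \qed

\section{Proofs of the Upper Bounds}\label{sec:upper}

For the analysis, extend $f$ to a convex $1$-Lipschitz function on $\R^d$. For $f\in\mathcal P_N$ we use its defining formula. Each algorithm below stops and returns $0$ if it is about to query outside $B_2^d$.

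Throughout, $z\sim N(0,I_d)$ and $f_\sigma(x):=\E f(x+\sigma z)$. The function $f_\sigma$ is convex, and
\[
f\le f_\sigma\le f+\sigma\sqrt d,\qquad \nabla f_\sigma(x)=\E\nabla f(x+\sigma z)=\sigma^{-1}\E[f(x+\sigma z)z].
\]
The last formula shows that $\nabla f_\sigma$ is $\sigma^{-1}$-Lipschitz. For a step $\omega>0$, let $\Delta_\omega f(w)$ be the vector with coordinates $(f(w+\omega e_i)-f(w))/\omega$. It costs $d+1$ values.

\begin{lemma}[Finite differences at a random point]\label{lem:fd}
If $w=x+\sigma z$, then $\E\|\Delta_\omega f(w)-\nabla f(w)\|\le d\omega/(2\sigma)$.
\end{lemma}

\begin{proof}
By convexity, every coordinate of the difference is nonnegative. The mean of coordinate $i$ is $(f_\sigma(x+\omega e_i)-f_\sigma(x))/\omega-\partial_if_\sigma(x)$, which is at most $\omega/(2\sigma)$. Sum over $i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

For $\epsilon\ge d^{-1/2}$, use \eqref{eq:known}. Otherwise put $n:=\lceil3d\log(27/(\epsilon\sqrt d))\rceil$, $\Gamma:=N(0,I_d/d)$ and $K_0:=\R^d$. In round $t\le n$, let $x_t$ be the barycenter of $\Gamma$ restricted to $K_{t-1}$. If $\|x_t\|>1-\epsilon/4$, put $a_t:=x_t/\|x_t\|$. If not, draw a new $z$ and put $w_t:=x_t+\sigma z$ and $a_t:=\Delta_\omega f(w_t)$. In both cases set
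\[
K_t:=K_{t-1}\cap\{x:\ip{a_t}{x-x_t}\le0\}.
\]
Return the point $w_t$ of least value, or $0$ if there is none. The cost is at most $(d+1)n\lesssim\Psi(d,\epsilon)$.

Choose first $\sigma$ and then $\omega\le\epsilon/16$ small enough, depending only on $d$ and $\epsilon$. By Lemma~\ref{lem:fd}, Markov's inequality and a union bound, with probability at least $1/2$ every $w_t$ satisfies
\[
\|w_t-x_t\|\le\epsilon/16,\qquad\|a_t-\nabla f(w_t)\|\le\epsilon/16 .
\]
On this event all queries are feasible. Suppose that it occurs and that no $w_t$ is $\epsilon$-optimal.

Let $x^\circ:=(1-\epsilon/2)x^\star$, where $x^\star$ minimizes $f$ on $B_2^d$. Then $\|a_t\|\le2$ and $\ip{a_t}{x^\circ-x_t}\le-\epsilon/4$ in every round. This is immediate when $a_t=x_t/\|x_t\|$. In the other case it follows from $\ip{\nabla f(w_t)}{x^\circ-w_t}\le f(x^\circ)-f(w_t)\le-\epsilon/2$. Hence every $a_t$ is nonzero, and
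\[
K_n\supseteq x^\circ+A,\qquad A:=\{y:|\ip{a_t}y|\le\epsilon/4\text{ for all }t\le n\}.
\]
Put $\lambda:=\epsilon\sqrt d/16\le1$. The set $A/\lambda$ is an intersection of $n$ symmetric slabs of half-width at least $2/\sqrt d$, each of $\Gamma$-measure at least $0.95$. The symmetry of $A$, radial monotonicity of the Gaussian density, and \v Sid\'ak's inequality give, in that order,
\[
\Gamma(K_n)\ge e^{-d/2}\,\Gamma(A)\ge e^{-d/2}\lambda^d\,\Gamma(A/\lambda)\ge e^{-d/2}\lambda^d\,0.95^n .
\]
Gr\"unbaum's inequality gives $\Gamma(K_n)\le(1-1/e)^n$. It follows that $1.5^n\le(27/(\epsilon\sqrt d))^d$, which contradicts the choice of $n$. \qed

\subsection{Proof of Theorem~\ref{thm:poly}}

The usual two-point gradient estimator has second moment $O(d)$. We reduce this to $O(d\kappa)$ by treating a small subspace separately. Constants in this subsection may depend on $\eta$.

\begin{lemma}[A gradient estimator with reduced variance]\label{lem:est}
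Let $f\in\mathcal P_N$, $x\in\R^d$, $\sigma>0$, $d\ge2$ and $m\ge d^\eta$. From $O(dm\kappa)$ values of $f$ one can form an unbiased estimate of $\nabla f_\sigma(x)$ with mean squared error at most $1/m$. Each query is within distance $\sigma(\|z\|+1)$ of $x$, for one of the Gaussian vectors $z$ drawn by the procedure.
\end{lemma}

\begin{proof}
Put $\psi(z):=f(x+\sigma z)/\sigma$. Its gradient $V:=\nabla\psi$ takes values in $\{a_1,\dots,a_N\}$ almost everywhere. Let $\Sigma:=\E VV^\top$.

\emph{The subspace.} Let $r:=\lceil d^{\eta/2}\rceil$ and $\omega:=\sigma/(dr)$. Draw $z_1,\dots,z_r$, and compute $\widehat V_l:=\Delta_\omega f(x+\sigma z_l)$. Let $P$ be the orthogonal projection onto their span. Put $Q:=I_d-P$ and $\lambda:=\|Q\Sigma Q\|_{\rm op}$. Since $\|QV(z_l)\|^2\le\|QV(z_l)\|\le\|V(z_l)-\widehat V_l\|$, Lemma~\ref{lem:fd} gives
\begin{equation}\label{eq:lambda}
\E\lambda\le\E\Bigl\|\Sigma-\frac1r\sum_lV(z_l)V(z_l)^\top\Bigr\|_{\rm F}+\frac1r\le\frac2{\sqrt r}.
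\end{equation}

\emph{The estimator.} For a new $z$, define
\[
A_P:=\frac{\psi(z)-\psi(Qz-Pz)}2,\qquad A_Q:=\frac{\psi(z)-\psi(Pz-Qz)}2,\qquad W:=A_P\,Pz+A_Q\,Qz .
\]
This uses three values. By reflection invariance, $\E[W\mid P]=\E[\psi(z)z]=\nabla f_\sigma(x)$. Since $|A_P|\le\|Pz\|$ and $|A_Q|\le\|z\|$,
\begin{equation}\label{eq:W}
\E\|W\|^2\le\E\|Pz\|^4+4d\,\E A_Q^2+\E\bigl[\|z\|^4\mathbf 1_{\|z\|>2\sqrt d}\bigr]\le3r^2+4d\,\E A_Q^2+O(1).
\end{equation}

\emph{The variance.} Condition on $P$. Expand $\psi=\sum_{\mathbf n}c_{\mathbf n}\mathrm H_{\mathbf n}$ in normalized Hermite polynomials, using coordinates adapted to $P$ and $Q$. Write $|\mathbf n|$ for the total degree and $|\mathbf n|_Q$ for the degree in the $Q$-coordinates. Then $A_Q$ consists of the terms with $|\mathbf n|_Q$ odd. Let $\mathsf U_\varrho$ be the Ornstein--Uhlenbeck operator, which multiplies $\mathrm H_{\mathbf n}$ by $\varrho^{|\mathbf n|}$. For $0<\varrho<1$,
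\[
\sum_{\mathbf n}|\mathbf n|\,c_{\mathbf n}^2=\E\|V\|^2\le1,\qquad
\sum_{\mathbf n}|\mathbf n|_Q\,\varrho^{|\mathbf n|-1}c_{\mathbf n}^2=\E_z\ip{QV}{\mathsf U_\varrho V}.
\]
Splitting the expansion at any degree $\ell>0$ gives
\[
\E_zA_Q^2\le\frac1\ell+\varrho^{-\ell}\,\E_z\ip{QV}{\mathsf U_\varrho V}.
\]
The scalar functions $V_i:=\ip{Qa_i}V$ satisfy $\|V_i\|_{L^2}^2=a_i^\top Q\Sigma Qa_i\le\lambda$. Take $q>2$ and $\varrho=(q-1)^{-1/2}$. Since $V(z)$ is one of the $a_i$, hypercontractivity gives
\[
\E_z\ip{QV}{\mathsf U_\varrho V}\le\E_z\max_{i\in[N]}|\mathsf U_\varrho V_i|\le\Bigl(\sum_i\|\mathsf U_\varrho V_i\|_{L^q}^q\Bigr)^{1/q}\le N^{1/q}\sqrt\lambda .
\]
Choose
\[
q:=3+\frac{8\log N}{\log r},\qquad \ell:=\frac{\log r}{8\log(q-1)} .
\]
Then $N^{1/q}\le r^{1/8}$ and $\varrho^{-\ell}=r^{1/16}$. Averaging over $P$ and using \eqref{eq:lambda}, we obtain
\[
\E A_Q^2\le\frac{8\log(q-1)}{\log r}+\sqrt2\,r^{-1/16}\lesssim\kappa .
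\]
Since $r^2\lesssim d^{1/4}$ and $\kappa\gtrsim1/\log d$, inequality \eqref{eq:W} gives $\E\|W\|^2\lesssim d\kappa$.

Keep $P$ fixed and average $O(dm\kappa)$ conditionally independent copies of $W$. The average is unbiased and has mean squared error at most $1/m$. Finding $P$ costs $r(d+1)\lesssim dm\kappa$ further values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(a)]
By \eqref{eq:known}, we may assume that $\kappa\le1$. Put $\sigma:=\epsilon/(16\sqrt d)$ and $X:=(1-\epsilon/4)B_2^d$. For a large constant $C_1$, set
\[
n:=\lceil C_1d^{1/4}/\epsilon\rceil,\qquad m:=\lceil C_1d^{-1/4}/\epsilon\rceil\ge d^\eta .
\]
Run $n$ steps of accelerated stochastic approximation on $f_\sigma$ over $X$, applying Lemma~\ref{lem:est} with new randomness at each step. By Appendix~\ref{app:tools}, the output satisfies
\[
\E f_\sigma(\widehat x)-\min_Xf_\sigma\le C\Bigl(\frac1{\sigma n^2}+\frac1{\sqrt{mn}}\Bigr)\le\frac\epsilon8 .
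\]
Moreover, $f\le f_\sigma$ and $\min_Xf_\sigma\le\min_{B_2^d}f+5\epsilon/16$. By Markov's inequality, $\widehat x$ is $\epsilon$-optimal with probability at least $3/4$.

The total cost is $O(ndm\kappa)=O(d\epsilon^{-2}\kappa)=O(d^3)$. Since $\Pp(\|z\|>2\sqrt d)\le e^{-d/2}$, for large $d$ all the Gaussian vectors drawn have norm at most $2\sqrt d$ with probability at least $3/4$. All queries are then feasible. The success probability is therefore at least $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(b)]
We use the method of \citet{Kelley}. Let $x_t$ minimize the maximum of the pieces found so far over $(1-\epsilon/4)B_2^d$, with $x_1=0$. Draw $w_t=x_t+\sigma z$ and compute $\Delta_\omega f(w_t)$.

The function $f$ is affine on each cell of an arrangement of at most $N^2$ hyperplanes. The probability that $w_t$ is within distance $\omega$ of one of them is at most $N^2\omega/\sigma$. Take $\sigma$ and then $\omega\le\epsilon/8$ small enough. With probability at least $1/2$, each of the first $N+1$ rounds has $\|w_t-x_t\|\le\epsilon/8$ and recovers the active piece at $w_t$ exactly.

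In one of these rounds the recovered piece is already known, and we return $w_t$. The current model is a $1$-Lipschitz minorant of $f$ that equals $f$ at $w_t$. Hence $f(w_t)\le\min_{B_2^d}f+\epsilon/4+\epsilon/8$.
\end{proof}

\appendix
\section{External Analytic and Probabilistic Tools}\label{app:tools}

Apart from \eqref{eq:known} and elementary Gaussian estimates, the proofs use the following results.

\begin{enumerate}[label=(\roman*)]
\item \textbf{Pr\'ekopa's theorem} \citep{Prekopa}. Integrating a log-concave function over some of its variables gives a log-concave function of the others.

\item \textbf{Brascamp--Lieb inequality} \citep{BL}. A probability density $e^{-U}$ with $U\in C^2(\R^n)$ and $\nabla^2U\succeq aI_n$, where $a>0$, has covariance at most $a^{-1}I_n$.

\item \textbf{Reverse logarithmic Sobolev inequality} \citep{AKSW}. Let $e^{-U}$ be a probability density with $U\in C^2(\R^n)$ and $aI_n\preceq\nabla^2U\preceq a'I_n$ for some $a,a'>0$. Then
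\[
\int e^{-U}\log\det\nabla^2U\le n\log(2\pi e)-2\Ent(e^{-U}),\qquad\text{where }\Ent(e^{-U})=\int Ue^{-U}.
\]

\item \textbf{Gr\"unbaum's inequality for log-concave measures} \citep{LV}. Under a log-concave probability density, every halfspace containing the barycenter has measure at least $1/e$.

\item \textbf{\v Sid\'ak's inequality} \citep{Sidak}. Under a centered Gaussian measure, an intersection of finitely many symmetric slabs has measure at least the product of their measures.

\item \textbf{Gaussian hypercontractivity} \citep{Nelson}. For $q\ge2$ and $\varrho=(q-1)^{-1/2}$, we have $\|\mathsf U_\varrho\psi\|_{L^q}\le\|\psi\|_{L^2}$ under the standard Gaussian measure.

\item \textbf{Accelerated stochastic approximation} \citep{Lan}. Let $X\subseteq B_2^d$ be nonempty, closed and convex, and let $F$ be convex with $L$-Lipschitz gradient. Suppose that each oracle call, using independent randomness, returns an unbiased estimate of $\nabla F$ with mean squared error at most $s^2$. After $n$ calls at points of $X$, the method returns $\widehat x\in X$ with
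\[
\E F(\widehat x)-\min_XF\le C\Bigl(\frac L{n^2}+\frac s{\sqrt n}\Bigr),
\]
where $C$ is universal.
\end{enumerate}

\end{document}
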